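\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Mb}{\overline{\mathcal M}}

\begin{document}

\title{The Weil-Petersson metric and the slope of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Fix $g\ge 3$. We write ${\mathcal T}_g$ for the Teichm\"uller space, ${\mathcal M}_g$ for the moduli stack and $\Mb_g$ for its Deligne-Mumford compactification. Much of the complex geometry of ${\mathcal T}_g$ is governed by the Weil-Petersson metric and the lengths of closed geodesics. McMullen [17] combined the two into a K\"ahler metric equivalent to the Teichm\"uller metric, and Liu, Sun and Yau [14] compared it with the K\"ahler-Einstein metric. B.-Y. Chen [3] used the Weil-Petersson potential of Takhtajan and Teo [26] to construct holomorphic forms on ${\mathcal T}_g$ with prescribed jets, and so brought the Bergman metric into the same equivalence class.

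The forms in [3] are not invariant under the modular group, and the estimates depend on $g$. The birational geometry of $\Mb_g$ requires invariant forms, and the central question about them is how strongly they can vanish at infinity. Let $\lambda$ be the Hodge class and $\delta=\delta_0+\cdots+\delta_{[g/2]}$ the boundary class. The \emph{slope} of $\Mb_g$ is
$$
s_g=\inf\{a/b:\ a,b>0,\ a\lambda-b\delta\ \text{is effective}\}.
$$
The canonical class of the stack is $13\lambda-2\delta$. Thus, when $s_g<13/2$, the highest order to which an $m$-canonical form can vanish along the whole boundary is asymptotic to $m(13/s_g-2)$.

The Brill-Noether divisors of Harris, Mumford and Eisenbud [12], [7] have slope $6+12/(g+1)$, and Harris and Morrison [11] conjectured that no divisor has a smaller one. Farkas and Popa [9] disproved this, and Farkas [8] found infinitely many counterexamples. To our knowledge, however, every effective divisor found so far has slope greater than $6$, while the known lower bounds for $s_g$ are of order $1/g$ (cf. [11], [4], [20]). Whether $s_g$ stays above $6$, or above any positive constant, is a long-standing problem (cf. [11] and the survey [5]). We show that it does not, and we determine its order of magnitude.

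\bigskip

\textbf{Theorem 1.1.} \emph{There is an absolute constant $C$ such that for all $g\ge 3$,
$$
\log g-5\log\log g-C\ \le\ 2\pi\sqrt{12/s_g-1}\ \le\ 2\log(4g-2).
$$
In particular $s_g\rightarrow 0$ as $g\rightarrow\infty$, and}
$$
\frac{12\pi^2+o(1)}{(\log g)^2}\ \le\ s_g\ \le\ \frac{48\pi^2+o(1)}{(\log g)^2}.
$$

\bigskip

Unless stated otherwise, $C$ and $c$ denote positive constants that do not depend on the genus or on the number of marked points.

The lower bound for $s_g$ comes from an inequality between orders of vanishing and hyperbolic lengths, which holds in each genus with no error term. A simple closed geodesic has \emph{type $0$} if it is nonseparating, and \emph{type $i$} if it cuts off a subsurface of genus $i\le g/2$. Let ${\rm sys}_g$ be the largest systole of a closed hyperbolic surface of genus $g$.

\bigskip

\textbf{Theorem 1.2.} \emph{Suppose that $a\lambda-\sum b_i\delta_i$ is effective on $\Mb_g$, with $b_i>a/12>0$ for all $i$. Then there is a closed hyperbolic surface of genus $g$ on which, for each $i$, every simple closed geodesic of type $i$ has length at least $2\pi\sqrt{12b_i/a-1}$. Consequently}
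$$
s_g\ \ge\ \frac{48\pi^2}{4\pi^2+{\rm sys}_g^2}.
$$

\bigskip

For example, the value $s_3=9$ yields a surface of genus $3$ with systole at least $3.62$, while the Klein quartic has systole $3.93\ldots$

The surface in Theorem 1.2 is a point where a modular form has maximal norm. This device is classical for Siegel modular forms (cf. [22]). The new step is an exact computation of the Weil-Petersson potential at the boundary of McMullen's complex earthquake discs [16]. It rests on the same primitive of the Weil-Petersson form that underlies [3]. The upper bound for $s_g$ is a count of sections. Tai [25] obtained Siegel modular forms of small slope by counting the conditions imposed by one boundary divisor. Here a single such step is not enough, and we iterate it through about $g/(\log g)^3$ genera, using the volume estimates of Mirzakhani and Zograf [18], [19]. Schumacher and Trapani [24] had earlier related effective divisors to Weil-Petersson volumes, in order to estimate the volumes.

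\bigskip

\textbf{Remark.} The two theorems give ${\rm sys}_g\ge \log g-5\log\log g-C$ in every genus. For comparison, Buser and Sarnak [2] obtain the leading constant $4/3$ along a sequence of genera, and Liu and Petri [15] obtain $2/9$ in all large genera. This is a by-product, and we claim no priority for its leading constant.

\section{A review of Teichm\"uller and moduli theory}
This section collects the published results on which the proofs depend.

\bigskip

The cotangent space of ${\mathcal T}_g$ at $X$ consists of the holomorphic quadratic differentials on $X$, and their $L^1$ norm is dual to the Teichm\"uller norm $\|\cdot\|_T$. By Royden's theorem [23], a holomorphic map $E$ from the upper half plane to ${\mathcal T}_g$ satisfies
\begin{equation}\label{royden}
\|E'(x+iy)\|_T\le 1/(2y).
\end{equation}
We normalize the Weil-Petersson K\"ahler form so that Wolpert's formula [27] reads $\omega=\sum d\ell_i\wedge d\tau_i$ in Fenchel-Nielsen coordinates.

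Marked projective structures form a holomorphic affine bundle over ${\mathcal T}_g$, modeled on the cotangent bundle. Fuchsian uniformization gives a real-analytic section $\sigma_F$. Simultaneous uniformization with a fixed second surface gives a holomorphic section $\sigma_{QF}$.

\bigskip

\textbf{Theorem 2.1.} (cf. Theorem 1.5 in [17], and [26]) \emph{The $(1,0)$-form $\beta=\sigma_F-\sigma_{QF}$ on ${\mathcal T}_g$ is bounded in the Teichm\"uller norm, and $d\beta=c_0\omega$ for a nonzero complex constant $c_0$.}

\bigskip

We also need the stacks $\Mb_{h,n}$ of stable curves of genus $h\ge 1$ with $n$ marked points, for which we refer to [1]. Line bundles are written additively, $\psi_i$ is the cotangent line at the $i$-th point, and $\delta$ is the total boundary. The line bundle
$$
\kappa=12\lambda-\delta+\psi_1+\cdots+\psi_n
$$
is ample, and each $\psi_i$ is nef. For $h\ge 3$ put
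$$
t_h=\sup\{t:\ \kappa-t\delta\ \text{is pseudoeffective on }\Mb_h\}>0.
$$
Since $\kappa$ is ample, $\kappa-t\delta$ is ${\bf Q}$-effective for all rational $0\le t<t_h$. Hence
\begin{equation}\label{st}
t_h=12/s_h-1.
\end{equation}

\textbf{Theorem 2.2.} (cf. [27], [28], [10]) \emph{The line bundle $\kappa$ on $\Mb_g$ carries a continuous Hermitian metric which is smooth on ${\mathcal M}_g$ and has Chern form $\omega/2\pi^2$ there.}

\bigskip

The boundary of $\Mb_{h,n}$ has normal crossings, with one local branch for each node. Its components are the images of the gluing maps $\xi$ defined on
$$
\Mb_{h-1,n+2}\qquad\text{and}\qquad \Mb_{a,|S|+1}\times\Mb_{h-a,n-|S|+1},\quad S\subset\{1,\ldots,n\}.
$$
The pullback $\xi^\ast\kappa$ is the sum of the bundles $\kappa$ of the factors, and $\xi^\ast\psi_i=\psi_i$. The conormal bundle of $\xi$ is $\psi'+\psi''$, the sum of the cotangent lines at the two glued points.

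We denote by $\delta_{0,S}$, $|S|\ge 2$, the boundary divisors with $a=0$. All other boundary divisors, and the corresponding nodes, will be called \emph{essential}, and their sum is denoted by $\delta'$. For $h\ge 3$ let $\Pi:\Mb_{h,n}\rightarrow\Mb_h$ be the forgetful map. Let $\eta_i$ be the pullback of $\psi_1$ under the map to $\Mb_{h,1}$ that remembers only the $i$-th point. Then $\eta_i$ is nef, and
\begin{equation}\label{forget}
\delta'=\Pi^\ast\delta,\qquad \psi_i=\eta_i+\sum_{S\ni i}\delta_{0,S},\qquad
\kappa=\Pi^\ast\kappa+\sum_i\psi_i-\sum_S\delta_{0,S}.
\end{equation}

The Weil-Petersson volume polynomials are
$$
V_{h,n}(L_1,\ldots,L_n)=\int_{\Mb_{h,n}}\exp\Big(2\pi^2\kappa+\frac12\sum L_i^2\psi_i\Big),\qquad V_{h,n}=V_{h,n}(0).
$$

\textbf{Theorem 2.3.} (cf. Lemma 3.2 in [18], and [19]) \emph{For all stable pairs $(h,n)$ and all $L_i\ge 0$,
$$
V_{h,n}(L_1,\ldots,L_n)\le e^{(L_1+\cdots+L_n)/2}\,V_{h,n},\qquad V_{h,n+1}\le C(2h-2+n)V_{h,n}.
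$$
Moreover, for $h\ge 2$,}
$$
c\ \le\ \frac{\sqrt h\ V_{h,0}}{(4\pi^2)^{2h-2}(2h-3)!}\ \le\ C.
$$

\bigskip

Finally, an embedded hyperbolic disc in a closed surface of genus $g$ has area at most $4\pi(g-1)$, so that
\begin{equation}\label{sys}
{\rm sys}_g\le 2\log(4g-2).
\end{equation}
Parlier [21] proved that every closed hyperbolic surface of genus $g$ has a \emph{nonseparating} simple closed geodesic of length at most ${\rm sys}_g$.

\section{Weil-Petersson metric on earthquake discs}
Fix $X\in{\mathcal T}_g$ and a simple closed geodesic $\gamma$ on $X$, of type $i$ and length $\ell$. Cut $X$ along $\gamma$ and attach a half-infinite flat cylinder of circumference $\ell$ to each of the two boundary curves. These cylinders are punctured unit discs with coordinates $u$ and $v$, normalized so that $u=1$ and $v=1$ come from the same point of $\gamma$. The coordinates extend a little beyond the unit circles, into the collar of $\gamma$. Plumbing by the equation $uv=q$ gives a family of stable curves, that is, a holomorphic map
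$$
\Phi:\{|q|<1+\epsilon\}\rightarrow\Mb_g .
$$
We have $\Phi(1)=X$, the point $\Phi(0)$ lies on the divisor $\delta_i$, and all other fibers are smooth.

Write $q=e^{2\pi i\zeta/\ell}$ with $\zeta=x+iy$. Then $\Phi$ lifts to a holomorphic map $\zeta\mapsto E(\zeta)\in{\mathcal T}_g$, the \emph{complex earthquake} of [16]. For $y\ge 0$, the surface $E(\zeta)$ is obtained from $X$ by twisting a distance $x$ along $\gamma$ and grafting a flat cylinder of height $y$. The translation $\zeta\mapsto\zeta+\ell$ corresponds to a Dehn twist.

The Fuchsian projective structure of $X\setminus\gamma$ extends over the two cylinders, with charts $u^{\ell/2\pi i}$ and $v^{\ell/2\pi i}$. In these charts the gluing is a M\"obius map that depends holomorphically on $\zeta$. So $E(\zeta)$ carries a projective structure $Z(\zeta)$ which is holomorphic in $\zeta$, and
\begin{equation}\label{fuchs}
Z(\zeta)=\sigma_F(E(\zeta))\qquad\text{for real }\zeta .
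\end{equation}
In this section, constants may depend on $X$ and $\gamma$.

\bigskip

\textbf{Lemma 3.1.} \emph{$\displaystyle\int_{0<|q|<1}\Phi^\ast\omega=\ell^2/2$.}

\bigskip

\emph{Proof.} Choose a pants decomposition whose first curve is $\gamma$, and set
$$
P=\frac{\ell_1^2}{2}\,d\Big(\frac{\tau_1}{\ell_1}\Big)+\sum_{j>1}\ell_j\,d\tau_j .
$$
Then $dP=\omega$, and $P$ is invariant under the Dehn twist about $\gamma$. Its integral over a full Fenchel-Nielsen twist along $\gamma$, starting from a surface $Y$, is $\pm\ell_1(Y)^2/2$.

Apply Stokes' theorem to $E^\ast P$ on the rectangle $[0,\ell]\times[0,y]$. The vertical sides cancel, and the bottom side contributes $\pm\ell^2/2$. Since the area is nonnegative, it suffices to show that the integral of $P$ over the image $\alpha_y$ of the top side tends to $0$ as $y\rightarrow\infty$.

By (\ref{royden}), the Teichm\"uller length of $\alpha_y$ is at most $\ell/2y$. The surface $E(iy)$ contains an annulus of modulus $y/\ell$ around $\gamma$, so $\ell_1(E(iy))\le\pi\ell/y$. Let $\alpha_y'$ be the Fenchel-Nielsen twist path with the same endpoints as $\alpha_y$. The twist can be spread over the collar of $\gamma$, whose modulus tends to infinity. Hence the Teichm\"uller length of $\alpha'_y$ also tends to $0$. The form $P-\beta/c_0$ is closed and ${\mathcal T}_g$ is simply connected, so
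$$
\int_{\alpha_y}P=\pm\frac12\,\ell_1(E(iy))^2+\frac1{c_0}\Big(\int_{\alpha_y}\beta-\int_{\alpha_y'}\beta\Big).
$$
The right side tends to $0$ by Theorem 2.1. \hfill$\Box$

\bigskip

The form $\Phi^\ast\omega$ has no reason to be rotation invariant. Nevertheless, on the unit circle its potential behaves to first order like a radial function.

\bigskip

\textbf{Proposition 3.2.} \emph{There is a holomorphic frame $e$ of $\Phi^\ast\kappa$ on $\{|q|<1+\epsilon\}$ such that $\varphi=-\log\|e\|^2$ satisfies}
$$
\varphi=0,\qquad \frac{\partial\varphi}{\partial |q|}=\frac{\ell^2}{2\pi^2}\qquad\text{on }|q|=1.
$$

\bigskip

\emph{Proof.} Start with any holomorphic frame. By Theorem 2.2, $\varphi$ is continuous, and for $q\neq 0$ it is smooth with $\frac{i}{2\pi}\partial\bar\partial\varphi=\Phi^\ast\omega/2\pi^2$. Thus $\varphi$ is subharmonic on the whole disc, its gradient is locally integrable, and its Riesz measure has no atom at $0$. Lemma 3.1 gives
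\begin{equation}\label{mass}
\frac1{2\pi i}\int_{|q|=1}\partial\varphi=A,\qquad A:=\frac{\ell^2}{4\pi^2}.
\end{equation}

Pairing a quadratic differential with a tangent vector, define
$$
\theta=\big\langle\,\sigma_F(E(\zeta))-Z(\zeta),\ E'(\zeta)\,\big\rangle\,d\zeta .
$$
This $(1,0)$-form does not depend on the marking, so it descends to $0<|q|<1+\epsilon$. By (\ref{fuchs}) it vanishes at every point of the unit circle. The difference $\theta-E^\ast\beta$ is a holomorphic $1$-form in $\zeta$, because $\sigma_{QF}\circ E$ and $Z$ are both holomorphic. Hence $d\theta=c_0\Phi^\ast\omega$. For a suitable constant $c_1$, the $(1,0)$-form
$$
\Theta=\partial\varphi-c_1\theta
$$
is therefore closed, and so holomorphic, on the punctured disc.

Next we bound $\theta$ near $q=0$. For $y>0$ let $\rho$ be the Thurston metric of $Z(\zeta)$. It is hyperbolic on $X\setminus\gamma$ and flat on the grafted cylinder, so its area is $4\pi(g-1)+\ell y$. Each point of the universal cover of $E(\zeta)$ lies in a region which the developing map identifies with a round disc, and whose Poincar\'e metric equals $\rho$ at that point (cf. [6]). The Fuchsian uniformizing map is univalent on this disc. The Kraus-Nehari inequality then gives $|\sigma_F-Z|\le\frac32\rho^2$, whence
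$$
\|\sigma_F(E(\zeta))-Z(\zeta)\|_{L^1}\le C(1+y).
$$
By (\ref{royden}), $\theta/d\zeta$ is bounded for $y\ge 1$. In other words, $\theta/dq=O(1/|q|)$.

It follows that $\Theta/dq$ is integrable near $0$, so it has at most a simple pole there. Since $\Theta=\partial\varphi$ on the unit circle, (\ref{mass}) shows that the residue is $A$. Thus
$$
\Theta=A\,\frac{dq}{q}+dH
$$
with $H$ holomorphic on the disc. Multiplying the frame by $\exp H$ replaces $\varphi$ by $\varphi-2\,{\rm Re}\,H$. After this change $\partial\varphi=A\,dq/q$ at every point of the unit circle. So $\varphi$ is constant on the circle and has radial derivative $2A$. Multiplying the frame by a constant makes $\varphi$ vanish there. \hfill$\Box$

\section{Proofs of Theorems 1.1 and 1.2}
We begin with Theorem 1.2. After scaling, we may assume that $a=12k$ and $b_i=k+j_i$ with positive integers $k,j_i$, and that there is a nonzero section $F$ of $k\kappa$ vanishing to order at least $j_i$ along $\delta_i$. The norm $\|F\|$ is continuous on the compact space $\Mb_g$ and vanishes on the boundary. It therefore attains its maximum at a smooth curve $X$.

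Let $\gamma$ be a simple closed geodesic of type $i$ and length $\ell$ on $X$, and take $\Phi$, $e$ and $\varphi$ as in Section 3. Write $\Phi^\ast F=f\,e^{\otimes k}$. Then $f$ is holomorphic, it vanishes to order at least $j_i$ at $0$, and $|f|^2\exp(-k\varphi)$ has a positive maximum at $q=1$. Since $\varphi=0$ on the unit circle, $|f|\le|f(1)|$ there. The Schwarz lemma gives $|f(r)|\le r^{j_i}|f(1)|$ for $0<r<1$. On the other hand $q=1$ is an interior point of the domain of $\Phi$, hence a critical point of $\log|f|^2-k\varphi$. By Proposition 3.2,
$$
2j_i\ \le\ \frac{d}{dr}\log|f(r)|^2\Big|_{r=1}\ =\ k\,\frac{\ell^2}{2\pi^2}.
$$
Thus $\ell\ge 2\pi\sqrt{j_i/k}=2\pi\sqrt{12b_i/a-1}$. The systole of $X$ is realized by a simple closed geodesic, so taking all $b_i$ equal we obtain
\begin{equation}\label{upper}
2\pi\sqrt{t_g}\le{\rm sys}_g .
\end{equation}
In view of (\ref{st}), this proves Theorem 1.2. Together with (\ref{sys}) it also proves the right-hand inequality in Theorem 1.1.

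\bigskip

For the left-hand inequality we count sections. Given an integer $k\ge 1$ and nonnegative integers $j$ and $m=(m_1,\ldots,m_n)$, set
$$
W_{h,n}(m,j)=H^0\Big(\Mb_{h,n},\ k\kappa+\sum m_i\psi_i-j\delta'\Big).
$$
We view it as the space of sections of $k\kappa+\sum m_i\psi_i$ that vanish to order at least $j$ along every essential boundary divisor.

Suppose that a section $F$ of $k\kappa+\sum m_i\psi_i$ vanishes to order at least $\nu$ along the image of a gluing map $\xi$. Its Taylor coefficient of order $\nu$ in the normal direction is a section of
$$
\xi^\ast\Big(k\kappa+\sum m_i\psi_i\Big)+\nu(\psi'+\psi''),
$$
and this coefficient is zero if and only if $F$ vanishes to order at least $\nu+1$. An essential node of a curve in one of the factors remains essential after gluing. Since the boundary has normal crossings, we get:

\bigskip

$(\ast)$ \emph{If $F\in W_{h,n}(m,j)$, then this coefficient vanishes to order at least $j$ along every essential boundary divisor of each factor.}

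\bigskip

Our first lemma says that a moderate number of marked points has little effect on the possible orders of vanishing.

\bigskip

\textbf{Lemma 4.1.} \emph{Let $h\ge 4$, $n\le h$ and $0\le m_i\le Mk$. If $W_{h,n}(m,j)\neq 0$, then}
$$
\frac jk\ \le\ t_h\Big(1+\frac{n(1+M)}{h}\Big).
$$

\bigskip

\emph{Proof.} For a divisor class $D$ on $\Mb_{h,n}$ put
$$
p(D)=(2h-2)^{-n}\,\Pi_\ast(D\cdot\eta_1\cdots\eta_n).
$$
The $\eta_i$ are nef, so $p$ sends effective classes to pseudoeffective classes on $\Mb_h$.

The $\eta_i$ are pulled back from the $n$-fold fiber power of the universal curve, onto which $\Mb_{h,n}$ maps birationally. This map takes $\delta_{0,S}$ birationally onto a diagonal if $|S|=2$, and contracts it if $|S|\ge 3$. The relative dualizing class of the universal curve has degree $2h-2$ on the fibers, and its square pushes forward to $\kappa$. Hence $p(\Pi^\ast D)=D$ and
$$
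p(\eta_i)=\frac{\kappa}{2h-2},\qquad
p(\delta_{0,S})=\begin{cases}\kappa/(2h-2)^2&\text{if }|S|=2,\\ 0&\text{if }|S|\ge 3.\end{cases}
$$
By (\ref{forget}), $p(\psi_i)$ is a multiple of $\kappa$ with coefficient
$$
\frac1{2h-2}\Big(1+\frac{n-1}{2h-2}\Big)\le\frac1h,
$$
and $p(\kappa)$ is a multiple of $\kappa$ with coefficient at most $1+n/h$. So the effective class $k\kappa+\sum m_i\psi_i-j\delta'$ is sent to $k'\kappa-j\delta$ with $k'\le k(1+n(1+M)/h)$. Adding a nonnegative multiple of $\kappa$ preserves pseudoeffectivity, and the lemma follows from the definition of $t_h$. \hfill$\Box$

\bigskip

\textbf{Lemma 4.2.} \emph{For $h\ge 5$ one has $t_h\le t_{h-1}\big(1+C(\log h)^2/h\big)$.}

\bigskip

\emph{Proof.} Let $F$ be a nonzero section of $k\kappa$ on $\Mb_h$ vanishing to order at least $j\ge 1$ along the whole boundary, and let $\nu$ be its exact order along $\delta_0$. By Theorem 1.2 there is a surface of genus $h$ all of whose nonseparating simple closed geodesics have length at least $2\pi\sqrt{\nu/k}$. Parlier's theorem and (\ref{sys}) then give $\nu/k\le C(\log h)^2$.

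By $(\ast)$, the coefficient of order $\nu$ along $\delta_0$ is a nonzero element of $W_{h-1,2}((\nu,\nu),j)$. Lemma 4.1 yields $j/k\le t_{h-1}(1+C(\log h)^2/h)$. Now take the supremum over $j/k$. \hfill$\Box$

\bigskip

From now on we write $N=3h-3+n$, $\chi=2h-2+n$ and $K=k/2\pi^2$.

\bigskip

\textbf{Lemma 4.3.} \emph{There is an absolute constant $C_0$ with the following property. Let $T>0$, put $L=2\pi\sqrt T$ and $B=C_0e^{L/2}$, and fix a stable pair $(h,n)$ with $h\ge 1$. For all sufficiently large $k$ and all $0\le m_i\le Tk$,
$$
\dim W_{h,n}(m,0)\ \le\ U_{h,n}:=C_0\,B^n\,(4\pi^2)^{\chi}\,(\chi-1)!\,K^N .
$$
If $h\ge 3$ and $k$ is large, then also $\dim W_{h,0}(0)\ge c\,h^{-1/2}\,U_{h,0}$.}

\bigskip

\emph{Proof.} A fixed multiple of each of $\kappa,\psi_1,\ldots,\psi_n$ descends to a line bundle on the coarse moduli space, which is a projective variety. So the direct image of $k\kappa+\sum m_i\psi_i$ on the coarse space is one of finitely many coherent sheaves of rank at most one, twisted by a nonnegative combination of these line bundles. For large $k$ its higher cohomology vanishes for all $m_i\ge 0$, by Fujita's theorem (Theorem 1.4.35 in [13]). Its Euler characteristic is a polynomial on each residue class, and the generic stabilizer of the stack has order at most $2$. Therefore, uniformly for $0\le m_i\le Tk$,
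$$
\dim W_{h,n}(m,0)\le\frac2{N!}\int_{\Mb_{h,n}}\Big(k\kappa+\sum m_i\psi_i\Big)^N+O(k^{N-1}),
$$
where the implied constant depends on $h,n,T$. As $\kappa$ and the $\psi_i$ are nef, the integral increases with the $m_i$. For large $k$ the right side is thus at most
$$
3K^NV_{h,n}(L,\ldots,L)\le 3K^Ne^{nL/2}\,V_{h,n}.
$$
Theorem 2.3 and induction on $n$, starting from $V_{h,0}$ or $V_{1,1}$, give $V_{h,n}\le C^{n+1}(4\pi^2)^\chi(\chi-1)!$. This proves the upper bound.

If $n=0$ and $h\ge 3$, the generic stabilizer is trivial, and the same argument gives $\dim W_{h,0}(0)\sim K^NV_{h,0}$ as $k\rightarrow\infty$. The lower bound follows from Theorem 2.3. \hfill$\Box$

\bigskip

The numbers $U_{h,n}$ behave well under gluing. Each gluing preserves the total value of $\chi$, while the source has dimension $N-1$ and two more marked points. For $h\ge 2$ we get
\begin{equation}\label{nonsep}
U_{h-1,n+2}=\frac{B^2}{K}\,U_{h,n}.
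\end{equation}
For $1\le a\le h/2$ and $0\le s\le n$, Euler's beta integral gives
$$
U_{a,s+1}\,U_{h-a,n-s+1}=\frac{C_0B^2}{K}\,U_{h,n}\int_0^1z^{2a-2+s}(1-z)^{2(h-a)-2+n-s}\,dz .
$$
If we multiply by $\binom ns$ and sum over $s$, the binomial theorem turns the integrals into
$$
\int_0^1z^{2a-2}(1-z)^{2(h-a)-2}\,dz\ \le\ 16^{1-a}.
$$
Since $\sum_{a\ge 1}2^a16^{1-a}<3$, we conclude that
\begin{equation}\label{sep}
\sum_{1\le a\le h/2}2^a\sum_{s=0}^n\binom ns\,U_{a,s+1}\,U_{h-a,n-s+1}\ \le\ \frac{3C_0B^2}{K}\,U_{h,n}.
\end{equation}

\bigskip

We can now finish the proof of Theorem 1.1. Enlarging $C$ takes care of any finite set of genera, so we assume that $g$ is large. Put
$$
r=\big[\,g/(\log g)^3\,\big],\qquad G=g+r .
$$
By Lemma 4.2, $t_h\le t_g(1+C/\log g)$ for $g\le h\le G$. Let $C_1$ be an absolute constant, and choose a rational number $T$ with
\begin{equation}\label{T}
t_g\Big(1+\frac{C_1}{\log g}\Big)\le T\le t_g\Big(1+\frac{2C_1}{\log g}\Big).
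\end{equation}
By (\ref{sys}) and (\ref{upper}), $1+T\le(\log g)^2$ for large $g$. Hence, for $g\le h\le G$ and $n\le 2r$,
$$
t_h\Big(1+\frac{n(1+T)}{h}\Big)\le t_g\Big(1+\frac{C}{\log g}\Big)\Big(1+\frac{2}{\log g}\Big)<T,
$$
provided that $C_1$ was chosen large enough.

Let $k$ be such that $J=Tk$ is an integer. Only finitely many pairs $(h,n)$ will occur below, and we take $k$ so large that Lemma 4.3 applies to all of them. Define
$$
w_{h,n}(j)=\max\{\dim W_{h,n}(m,j):\ 0\le m_1,\ldots,m_n\le J\}.
$$
Lemma 4.1 and the last inequality show that
\begin{equation}\label{zero}
w_{h,n}(J)=0\qquad\text{for }g\le h\le G,\ n\le 2r .
\end{equation}

Let $0\le j<J$ and $h\ge 2$. To an element of $W_{h,n}(m,j)$ assign its coefficients of order $j$ along all the essential boundary divisors. The kernel of this linear map is $W_{h,n}(m,j+1)$. By $(\ast)$, the coefficient along the nonseparating divisor lies in $W_{h-1,n+2}((m,j,j),j)$. Along a separating divisor with genera $a\le h-a$, the coefficient lies in a tensor product of spaces of sections on the two factors. We bound the first factor by Lemma 4.3, and on the second we retain the vanishing given by $(\ast)$. This yields
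\begin{equation}\label{rec}
\begin{split}
w_{h,n}(j)\ \le\ & w_{h,n}(j+1)+w_{h-1,n+2}(j)\\
&+\sum_{1\le a\le h/2}\ \sum_{s=0}^n\binom ns\,U_{a,s+1}\,w_{h-a,n-s+1}(j).
\end{split}
\end{equation}

Set $\varepsilon=(2+3C_0)B^2/K$, which is less than $1$ for large $k$. We claim that
\begin{equation}\label{claim}
w_{h,n}(j)\ \le\ 2^{\,g-h}\,(1-\varepsilon)^{\,j-J}\,U_{h,n}
\end{equation}
for all stable pairs with $1\le h\le G$ and $n\le 2(G-h)$, and all $0\le j\le J$.

For $h\le g$ this follows from Lemma 4.3. For $h>g$ we use induction on $h$, and for fixed $h$ descending induction on $j$. The case $j=J$ is (\ref{zero}). Let $j<J$, and denote the right side of (\ref{claim}) by $R$. The pairs $(h-1,n+2)$ and $(h-a,n-s+1)$ again lie in the stated range. So the induction hypothesis, together with (\ref{nonsep}), (\ref{sep}) and (\ref{rec}), gives
$$
w_{h,n}(j)\ \le\ (1-\varepsilon)R+\frac{2B^2}{K}\,R+\frac{3C_0B^2}{K}\,R\ =\ R .
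$$
This proves the claim.

Now take $(h,n,j)=(G,0,0)$ in (\ref{claim}) and compare with the lower bound in Lemma 4.3:
$$
c\,G^{-1/2}\ \le\ 2^{-r}(1-\varepsilon)^{-J}.
$$
The product $\varepsilon J=2\pi^2(2+3C_0)C_0^2\,Te^{L}$ does not depend on $k$. Letting $k\rightarrow\infty$, we obtain
$$
c\,G^{-1/2}\ \le\ 2^{-r}\exp(C\,Te^L).
$$
Thus $Te^L\ge cr$ for large $g$. Since $T\le(\log g)^2$, it follows that
$$
L\ \ge\ \log g-5\log\log g-C .
$$
Finally, (\ref{T}), (\ref{upper}) and (\ref{sys}) give
$$
L=2\pi\sqrt T\le 2\pi\sqrt{t_g}\,\Big(1+\frac{C_1}{\log g}\Big)\le 2\pi\sqrt{t_g}+C .
$$
By (\ref{st}) this is the left-hand inequality in Theorem 1.1, and the proof is complete. \hfill$\Box$

\bigskip

\textbf{Remark.} The argument does not exhibit a divisor of slope less than $6$, and we have not estimated the first genus in which one exists. It also leaves a factor $4$ between the constants in Theorem 1.1. By Theorem 1.2, any improvement of the constant $48\pi^2$ would give surfaces with systole at least $(1+c)\log g$ in all large genera. Conversely, any improvement of the leading constant $2$ in (\ref{sys}) would raise the constant $12\pi^2$.

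\end{document}
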